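\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\MM}{\mathbb M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\fC}{\mathfrak C}
\newcommand{\T}{\mathsf T}
\newcommand{\E}{\mathsf E}
\newcommand{\Z}{\mathsf Z}
\newcommand{\W}{\mathsf W}
\newcommand{\LL}{\mathsf L}
\newcommand{\ee}{\mathsf e}
\newcommand{\pt}{\mathsf{pt}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\rel}{\mathrm{rel}}
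\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}

\begin{document}
\setcounter{section}{-1}

\title[Genus 1 Gromov-Witten theory of $\mathsf{Hilb}^n(K3)$]
{Genus 1 Gromov-Witten theory of $\mathsf{Hilb}^n(K3)$ and the Igusa cusp form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the reduced genus 1 primary Gromov-Witten invariants of all
hyperk\"ahler varieties of $K3^{[n]}$ type in primitive curve classes. For
$n\geq 3$, there are no other primary invariants of positive genus. The answer
is a closed formula for all $n$ at once. Its main terms are additive lifts of
quasi-Jacobi forms divided by the Igusa cusp form. The proof studies the
Donaldson-Thomas theory of $K3\times E$ as $E$ moves in $\Mbar_{1,1}$, and the
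lifts arise from the Noether-Lefschetz theory of products of elliptic curves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Hilbert schemes}
Let $X$ be a projective hyperk\"ahler variety of $K3^{[n]}$ type, that is, a
deformation of the Hilbert scheme $S^{[n]}$ of $n$ points of a $K3$ surface
$S$. For $\beta\neq0$, Gromov-Witten invariants of $X$ are defined by the
reduced virtual class of $\Mbar_{g,N}(X,\beta)$, which has dimension
$$(2n-3)(1-g)+1+N\,.$$
If $n\geq3$, all invariants of genus $g\geq2$ therefore vanish. In genus 1, the
string and divisor equations reduce the primary invariants to
\begin{equation}\label{basic}
\langle\gamma\rangle_{1,\beta}=\int_{[\Mbar_{1,1}(X,\beta)]^{\red}}\ev^*\gamma\,,
\qquad \gamma\in H^4(X,\QQ)\,.
\end{equation}
These numbers give the virtual class of the surface swept out by the elliptic
curves of class $\beta$. We will calculate them for every $n$ and every
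primitive $\beta$.

For $n=1$, the answer is due to Bryan and Leung \cite{BL}. For $n=2$, Cao,
Oberdieck, and Toda \cite{COT} derived formulas from the quasi-Jacobi and
holomorphic anomaly conjectures of \cite{O4}, which are proven there only in
genus 0. For $n\geq3$, we know of no earlier formula, even a conjectural one.
The count of elliptic curves with {\em fixed} $j$-invariant is known for all
$n$ by \cite{N2,O3,OPix,OS}, as conjectured in \cite{OP}. That count reduces to
genus 0 when the elliptic curve degenerates. In \eqref{basic}, the elliptic
curve varies.

For the Hilbert scheme of $\CC^2$, Iribar L\'opez, Pandharipande, and Tseng
\cite{IPT} evaluated the basic genus 1 series using the family of threefolds
$\CC^2\times E$ over $\Mbar_{1,1}$, and they matched the result with
Noether-Lefschetz cycles. Tseng and Yan \cite{TY} treat framed sheaves of
higher rank. Our starting point is the analogous family $S\times E$, where no
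torus acts.

\subsection{Generating series}
Let $S\to\Sigma=\PP^1$ be an elliptic $K3$ surface with 24 nodal fibers,
section $B$, and fiber class $F$. For $n\geq2$, we have
$H_2(S^{[n]},\ZZ)=H_2(S,\ZZ)\oplus\ZZ A$, where $A$ is the exceptional curve
class. Let
$$\beta_{d,r}=B+dF+rA\,,\qquad
(\beta_{d,r},\beta_{d,r})=2d-2-\frac{r^2}{2n-2}\,.$$
Every pair $(X,\beta)$ with $\beta$ primitive and effective deforms to some
$(S^{[n]},\beta_{d,r})$ with $\beta$ remaining of Hodge type
\cite{O2}, \cite[Section 1.3]{O4}. Define
$$\langle\gamma\rangle_1^{S^{[n]}}=\sum_{d\geq0}\sum_{r\in\ZZ}
\langle\gamma\rangle_{1,\beta_{d,r}}\,q^{d-1}(-y)^r\,.$$
For a subscheme $Z\subset S\times T$ with perfect structure sheaf and
$\alpha\in H^*(S)$, let
$$\mu(\alpha)=\pr_{T*}\big(\ch_2(\cO_Z)\cdot\alpha\big)\in H^*(T)\,.$$
On $T=S^{[n]}$, the class $\mu(\alpha)$ is the locus of subschemes meeting
$\alpha$.

\subsection{Modular forms}
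Let $\sigma(m)=\sum_{k|m}k$ for $m>0$, and let $\sigma(0)=-\frac1{24}$. We use
\begin{gather*}
G_2=\sum_{m\geq0}\sigma(m)q^m\,,\qquad \Delta=q\prod_{m\geq1}(1-q^m)^{24}\,,\\
\Theta=(y^{1/2}-y^{-1/2})\prod_{m\geq1}\frac{(1-yq^m)(1-y^{-1}q^m)}{(1-q^m)^2}\,,
\qquad \mathsf G=-\Theta^2\,(y\partial_y)^2\log\Theta\,.
\end{gather*}
The weight $k$ additive lift of a series $\phi=\sum c(j,r)q^jy^r$ is
$$\LL_k(\phi)=\sum_{n\geq1}\sum_{d\geq0}\sum_{r\in\ZZ}c(nd,r)
\sum_{i\geq1}i^{k-1}\,(y^rq^dQ^n)^i\,.$$
The Igusa cusp form is $\chi_{10}=\LL_{10}(\Theta^2\Delta)$. All series are
expanded with coefficients in $\QQ((y))$. In terms of the Weierstrass function
$\wp=\mathsf G/\Theta^2-2G_2$,
\begin{equation}\label{FJ}
\frac1{\chi_{10}}=\frac{1}{\Theta^2\Delta}\,Q^{-1}+\frac{24\wp}{\Delta}+O(Q)\,.
\end{equation}
Finally, let
$$\W=\frac{1}{Q\,\Theta^2\Delta}\prod_{k\geq1}\frac1{(1-\mathsf G^kQ^k)^{24}}\,,
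\qquad \E=\W-\frac1{\chi_{10}}=\frac{48G_2}{\Delta}+O(Q)\,.$$
The series $\E$ is the fixed $j$-invariant count mentioned above.

\subsection{The genus 1 invariants}
Let $D\in H^2(S,\QQ)$ be orthogonal to $B$ and $F$.

\begin{thm}\label{Main}
For all $n\geq2$, we have
\begin{align*}
\big\langle\mu(D)^2\big\rangle_1^{S^{[n]}}&=(D\cdot D)\,
\mathrm{Coeff}_{Q^{n-1}}\left[\frac{\LL_2(\Theta^2\,q\partial_qG_2)}{\chi_{10}}\right],\\
\big\langle\mu(F)^2\big\rangle_1^{S^{[n]}}&=
\mathrm{Coeff}_{Q^{n-1}}\left[\frac{2\,Q\partial_Q\LL_0(\Theta^2G_2)}{\chi_{10}}
-\frac{\E}{24}\right],\\
\big\langle\mu(\pt)\big\rangle_1^{S^{[n]}}&=
\mathrm{Coeff}_{Q^{n-1}}\left[\frac{q\partial_q\LL_0(\Theta^2G_2)}{\chi_{10}}
-\frac{\E}{24}\,q\partial_q\log\Theta\right].
\end{align*}
\end{thm}

For $n=1$, the first and third brackets both give $q\partial_qG_2/\Delta$. This
is the genus 1 formula of Bryan and Leung, which is not an input to our
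argument. The first bracket is symmetric in $q$ and $Q$, so the first invariant
is unchanged when the number of points $n$ and the degree $d$ are exchanged.

\begin{thm}\label{Recon}
Let $X$ be of $K3^{[n]}$ type with $n\geq2$, and let $\beta$ be primitive.
Every primary genus 1 invariant of $(X,\beta)$ is an explicit linear
combination of coefficients of the series of Theorem \ref{Main}.
\end{thm}

The combination is given in Section \ref{sec:recon}. For $n\geq3$, the primary
theory of positive genus is thus completely solved in primitive classes. We do
not treat imprimitive classes, which are the subject of the multiple cover
conjecture of \cite{O2}, nor the genus 2 invariants which exist for $n=2$.

\subsection{Donaldson-Thomas theory of the family}\label{introDT}
Let $M=M_{n,d,r}$ be the moduli stack of pairs $(C,Z)$ with finite automorphism
group, where
\begin{enumerate}
\item[$\bullet$] $C$ is a nonsingular curve of genus 1 or a cycle of rational
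curves,
\item[$\bullet$] $Z\subset S\times C$ is a 1-dimensional subscheme, flat over
$C$ near the nodes, of class $B+dF$ over $S$, of degree $n$ over $C$, and with
$\chi(\cO_Z)=r$.
\end{enumerate}
The stack $M$ is proper and has a reduced virtual class of dimension 1. Let
$\pi:\cC\to M$ be the universal curve. For $\gamma\in H^4(\cC)$ a polynomial in
the classes $\mu(\alpha)$, let
$$\Z(\gamma)=\sum_{n,d\geq0}\sum_{r}Q^{n-1}q^{d-1}(-y)^r
\int_{[M_{n,d,r}]^{\red}}\pi_*\gamma\,.$$

We use three known results. The first is the Igusa cusp form formula
\cite{OPix,OS}, in the Donaldson-Thomas form stated in \cite[Section 1.2]{O3}.
See also \cite{O1}.

\vspace{6pt}
\noindent{\bf Theorem A} (Oberdieck-Pixton, Oberdieck-Shen).
{\em For a fixed elliptic curve $E$,
$$\sum_{n,d,r}Q^{n-1}q^{d-1}(-y)^r
\int_{[\mathrm{Hilb}_r(S\times E,(B+dF,n))/E]^{\red}}1=-\frac1{\chi_{10}}\,.$$}

Let $\mathcal Q$ be the moduli space of 1-pointed genus 1 stable quasimaps to
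$S^{[n]}$ of a given degree \cite{N1}. Equivalently, $\mathcal Q$ is the
Hilbert scheme of curves in the threefolds $S\times C$ over $\Mbar_{1,1}$,
relative to the nodes and to the marking of $C$.

\vspace{6pt}
\noindent{\bf Theorem B} (Nesterov \cite{N2}).
{\em In every nonzero degree, the obstruction sheaf of $\mathcal Q$ surjects
onto $\cO$. For $n\geq2$ and $\gamma\in H^4(S^{[n]})$,
$$\langle\gamma\rangle_{1,\beta}=\int_{[\mathcal Q]^{\red}}\ev^*\gamma\,.$$}

Indeed, by the reduced wall-crossing formula of \cite{N2}, the two sides differ
by the integral of a multiple of $\ev_1^*\gamma$ over
$[\Mbar_{1,2}(S^{[n]},0)]^{\vir}$. Since $c_{2n-1}(S^{[n]})=0$, this virtual
class is $c_{2n}(S^{[n]})$, which is annihilated by $\gamma$.

For a finite subscheme $\eta$ of a $K3$ or abelian surface $Y$, let
$\Quot_Y(\eta;\Gamma,r)$ parameterize the rank 0 quotients of the ideal
$I_\eta$ with first Chern class $\Gamma\neq0$ and Euler characteristic $r$. Let
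$e^{\vir}$ denote its virtual Euler characteristic in the reduced theory.

\vspace{6pt}
\noindent{\bf Theorem C} (Oberdieck \cite[Theorem 1.2]{O3}).
{\em For $\eta\in S^{[n]}$,
$$\sum_{d,r}q^{d-1}y^r\,e^{\vir}\big(\Quot_S(\eta;B+dF,r)\big)
=\frac{\mathsf G^n}{\Theta^2\Delta}\,.$$}

\subsection{Noether-Lefschetz theory}
For an abelian surface $Y$ with origin $o$ and an effective class $\Gamma$, the
number $e^{\vir}(\Quot_Y(o;\Gamma,r))$ depends only upon $j=\Gamma^2/2$ and $r$
(Lemma \ref{univ}). We denote it by $\ee(j,r)$ and define
\begin{equation}\label{Phi}
\Phi=-\sum_{\substack{n,d\geq0\\(n,d)\neq0}}\ \sum_{m=0}^{nd}\ \sum_{r}
\sigma(m)\,\ee(nd-m,r)\sum_{k\geq1}\frac1k\,(y^rq^dQ^n)^k\,u^{k^2m}\,.
\end{equation}
Here $\sigma(m)$ appears as a Noether-Lefschetz number of the family of
products of a fixed and a varying elliptic curve.

\begin{thm}\label{DT}
After setting $u=1$, we have
$$\Z\big(\mu(D)^2\big)=-(D\cdot D)\frac{u\partial_u\Phi}{\chi_{10}}\,,\quad
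\Z\big(\mu(F)^2\big)=\frac{\frac1{24}-2Q\partial_Q\Phi}{\chi_{10}}\,,\quad
\Z\big(\mu(\pt)\big)=-\frac{q\partial_q\Phi}{\chi_{10}}\,.$$
\end{thm}

We will also prove $\sum\ee(j,r)q^jy^r=\Theta^2$, which makes $\Phi$ explicit.

\subsection{Proof strategy}
We introduce a torus action by deforming $S$ to the normal cone of a fiber.
Since $C$ degenerates as well, expansions in two directions are required. They
do not interfere, because $Z$ is always the union of a constant section and of
curves in fibers. Localization splits each integral of Theorem \ref{DT} into
the series of Theorem A and a vertex term on abelian surfaces. A second
localization, in the direction of $C$, converts Theorem \ref{DT} into Theorem
\ref{Main}. No Gromov-Witten/Donaldson-Thomas correspondence for families is
assumed.

Several ideas are borrowed. Passing to a fixed elliptic curve by extracting a
factor of the Hodge class is the key step of \cite{IPT}. The Noether-Lefschetz
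terms follow the pattern of Maulik and Pandharipande \cite{MP}. The use of
several cosections on flags is due to Pandharipande and Thomas \cite{PT} and was
developed in \cite{O3,OP2}. The description of Quot schemes as virtual
projective bundles is that of Gholampour and Thomas \cite{GT1,GT2}.

\section{Reduced classes and flags of ideals}

\subsection{Cosections}\label{cos}
Let $\cX$ be a Deligne-Mumford stack with a perfect obstruction theory of
virtual dimension $v$. Let $[E_0\to E_1]$ be a resolution of the virtual
tangent complex, and let $\mathsf C\subset E_1$ be the associated cone. Define
$$[\cX]_j=\big\{c(E_1)\cap s(\mathsf C)\big\}_{v+j}\,.$$
Then $[\cX]_0=[\cX]^{\vir}$. The class $c(E_1)\cap s(\mathsf C)$ depends only
upon $\cX$ and the Chern classes of $E_0-E_1$ \cite{Si}. So virtual classes may
be compared by comparing obstruction theories in $K$-theory, as we will do
without further comment.

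Suppose the obstruction sheaf surjects onto a sum of line bundles
$L_1\oplus\dots\oplus L_\ell$. By \cite{KL}, the cycle of $\mathsf C$ lies in
the kernel $E'\subset E_1$. Hence:
\begin{enumerate}
\item[(C1)] $[\cX]^{\vir}=\prod_i c_1(L_i)\cap 0^!_{E'}[\mathsf C]$.
\item[(C2)] If all $c_1(L_i)$ vanish, then $[\cX]_j=0$ for $j<\ell$ and
$[\cX]_\ell=0^!_{E'}[\mathsf C]$.
\end{enumerate}
In particular, the reduced class $[\cX]^{\red}=[\cX]_1$ is independent of the
surjective cosection used to define it, and vanishes in the presence of two
independent ones.

Our moduli spaces will parameterize ideal sheaves $I$ on threefolds with a map
$\rho$ to $S$. The rule $I\mapsto\det R\rho_*I$ defines a morphism to the
derived Picard scheme of $S$, and therefore a cosection
$$\sigma_S:\Ext^2(I,I)_0\to H^2(\cO_S)$$
which descends to the absolute obstruction sheaf. If $\sigma_S$ is surjective,
the derived fiber of this morphism yields a reduced perfect obstruction theory
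\cite{STV}. Virtual localization \cite{GP} then applies to the reduced class,
with reduced classes on the fixed loci.

\subsection{Flags}\label{flags}
Let $Y$ be a $K3$ surface, an abelian surface, or the product of an elliptic
curve with a cycle $C$ of rational curves. In the last case, all subschemes are
required to be flat over $C$ near the nodes. Their ideals are then perfect. The
dualizing sheaf of $Y$ is trivial in every case. Fix a finite subscheme $\eta$
of the nonsingular locus of $Y$.

Let $\CC^*$ act on $\PP^1$ with cotangent line $\tau$ at $0$, and let
$z=-c_1(\tau)$. An invariant subscheme $Z\subset Y\times\PP^1$ which equals
$\eta\times\PP^1$ away from $Y\times0$ corresponds to a {\em flag} of ideals
$$I_0\subset I_1\subset\cdots\subset I_\eta\,,\qquad I_i=I_\eta\ \text{ for }i\gg0\,.$$
Let $J_1\subsetneq\dots\subsetneq J_\ell\subsetneq J_{\ell+1}=I_\eta$ be the
distinct members. We call $\ell$ the {\em length} of the flag and set
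$$\Gamma=-\sum_ic_1(I_i)\,,\qquad r=\sum_i\chi(I_\eta/I_i)\,.$$
Deformations of $Z$ which fix the fiber $\eta$ over $\infty$ are governed by
$\RHom(I_Z,I_Z(-Y_\infty))[1]$. Let $\T$ and $N$ be the fixed and moving parts
of this complex.

\begin{lem}\label{flaglem}
\begin{enumerate}
\item[(i)] The line bundles $\det J_1,\dots,\det J_\ell$ induce a surjection
$H^1(\T)\to H^2(\cO_Y)^{\oplus\ell}$.
\item[(ii)] The derived restriction to $Y\times0$ satisfies
$\ch_2(\cO_Z|_{Y\times0})=[\eta]+z\Gamma$.
\item[(iii)] Let $Y$ be fixed, and let $I_0=\dots=I_{k-1}=J\neq I_k=I_\eta$.
Then $\T=\RHom(J,I_\eta/J)$ has rank $v\equiv\chi(I_\eta/J)\bmod2$, and
$$\frac1{e(N)}=(-1)^{(k-1)v}\sum_{i\geq0}c_i(\T^\vee)\,(kz)^{v-i}\,.$$
\end{enumerate}
\end{lem}

\begin{proof}
Invariant sheaves on $Y\times\mathbb A^1$ are chains of sheaves on $Y$, so
$$\T=\mathrm{Cone}\Big(\bigoplus_{j=1}^\ell\RHom(J_j,J_j)\to
\bigoplus_{j=1}^\ell\RHom(J_j,J_{j+1})\Big)\,.$$
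All endomorphisms of $J_{j+1}$ are scalars, so
$\Ext^2(J_j,J_{j+1})=\Hom(J_{j+1},J_j)^\vee=0$. Hence $H^1(\T)$ surjects onto
$\bigoplus\Ext^2(J_j,J_j)$, and taking traces proves (i). Part (ii) follows
from the $K$-theoretic identity
$$\cO_Z|_{Y\times0}=\cO_\eta+(1-\tau)\sum_i\tau^i\,[I_\eta/I_i]\,.$$

In (iii), let $P=I_\eta/J$ and $K=I_Z|_{Y\times0}=J+\tau^kP$. By localization
on $\PP^1$ and Serre duality,
$$\T+N=\frac{\RHom(I_\eta,I_\eta)-\RHom(K,K)}{1-\tau}
=\sum_{i=0}^{k-1}\tau^i\,\T-\sum_{i=1}^k\tau^{-i}\,\T^\vee\,.$$
The terms with $0<i<k$ cancel in pairs in the Euler class up to the sign
$(-1)^v$, which leaves $e(\tau^{-k}\T^\vee)$. Finally,
$v=\chi(P)+c_1(P)^2\equiv\chi(P)\bmod2$.
\end{proof}

\subsection{Quot schemes}\label{quot}
Let $Y$ be a $K3$ or abelian surface, and let $\Gamma\neq0$ be effective. The
kernel $J$ of a point of $\Quot_Y(\eta;\Gamma,r)$ is a twisted ideal sheaf of
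points, with moduli in
$$\mathcal N=\Pic^{-\Gamma}(Y)\times Y^{[l]}\,,\qquad l=r+|\eta|+\Gamma^2/2\,.$$
Every nonzero map $J\to I_\eta$ is injective and $\Ext^2(J,I_\eta)=0$. So
$\cV=\RHom(J,I_\eta)$ is a complex $[\cV_0\to\cV_1]$ of bundles on
$\mathcal N$, and the Quot scheme is the zero locus of a section of $\cV_1(1)$
on $\PP(\cV_0)$. The resulting virtual tangent bundle is
$$T_{\mathcal N}+\cV(1)-\cO=\T+\cO\,,$$
so the resulting virtual class is the reduced class. We write
$H=c_1(\cO(1))$.

\begin{lem}\label{univ}
For abelian $Y$, the number
$e^{\vir}(\Quot_Y(o;\Gamma,r))=\int_{[\Quot]^{\red}}c(\T)$ depends only upon
$\Gamma^2$ and $r$.
\end{lem}

\begin{proof}
After pushing forward to $\mathcal N$, the integrand is a polynomial in the
Chern classes of $T_{\mathcal N}$ and $\cV$ which depends only upon $\Gamma^2$
and $r$. Fix this polynomial and $l$. By Grothendieck-Riemann-Roch, the
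integral is the value at $\Gamma$ of a polynomial function on $H^2(Y,\QQ)$.
The function is defined by the tangent bundle, the universal subscheme, and the
Poincar\'e bundle on $\Pic^0(Y)\times Y^{[l]}\times Y$. It is therefore flat in
families of complex tori. Complex tori of dimension 2 form a connected family
with monodromy $\mathrm{SL}_4(\ZZ)$, whose image is Zariski dense in
$\mathrm{SO}(H^2(Y))$. So the function is a universal polynomial in the
intersection form.
\end{proof}

\section{The Noether-Lefschetz vertex}

\subsection{Definition}
Let $\fC$ be the smooth Artin stack of pairs $(C,p)$, where $C$ is a
nonsingular genus 1 curve or a cycle of rational curves and $p$ is a
nonsingular point. Let $\lambda$ be the Hodge class. On $\Mbar_{1,1}$, we have
$\lambda=\frac1{24}[\pt]$, where $[\pt]$ has degree 1.

In this section, $(F,0)$ is a fixed elliptic curve, $Y=F\times C$, and
$\eta=o=(0,p)$. A line bundle $\cO(\Gamma)$ on $Y$ has a degree $n$ on
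$F\times\{p\}$ and a degree $d$ on $\{0\}\times C$. It also defines a morphism
\begin{equation}\label{smap}
s:C\to\Pic^n(F)\cong F\,,
\end{equation}
whose degree we call $m$. If $C$ is singular, then $m=0$. If $C$ is
nonsingular, the class of $\Gamma$ is determined by $n$, $d$, and the
homomorphism $s-s(p)$. These data are arbitrary, and
$$\Gamma^2/2=nd-m\,.$$
A nonzero class is effective exactly when $n,d\geq0$ and $m\leq nd$.

Let $V$ be the stack parameterizing $(C,p)\in\fC$ together with a flag on
$F\times C$, with finite automorphism group. To a flag we attach the integer $r$
and the invariants $(n,d,m)$ of $\cO(\Gamma)=\bigotimes(\det I_i)^{-1}$. Each
piece $V_{n,d,m,r}$ is proper by \cite{LW}, and $\T$ is a perfect obstruction
theory relative to $\fC$. Flags of length 0 form a copy of $\Mbar_{1,1}$. Let
$V^+$ be the complement, and let $\epsilon:V\to\Mbar_{1,1}$ be the projection.

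\begin{prop}\label{vertex}
There is a series $\Phi'$ in $y$ alone for which
$$\sum_{n,d,m,r}Q^nq^du^m(-y)^r\;
\epsilon_*\frac{[V^+_{n,d,m,r}]^{\vir}}{e(N)}=\frac{\Phi+\Phi'}{z}\,[\pt]\,.$$
\end{prop}

\subsection{Proof of Proposition \ref{vertex}}
The length $\ell$ and the invariants $m_j$ of the bundles $\det J_j$ are
locally constant on $V$. There are two cases.

\vspace{6pt}
\noindent$\bullet$ Suppose all $m_j$ vanish. By rigidity, the maps
\eqref{smap} are constant on the fibers of the universal curve. So, locally on
$V$, each $\det J_j$ is an exterior product of line bundles on $F$ and $C$.
Such a bundle extends over every deformation of $C$. The surjection of Lemma
\ref{flaglem}(i) therefore descends to the absolute obstruction sheaf. The line
bundle $H^2(\cO_Y)$ has Chern class $-\lambda$, so the virtual class is
divisible by $(-\lambda)^\ell$ by (C1). It vanishes for $\ell\geq2$. For
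$\ell=1$, it is $\sigma(0)=-\frac1{24}$ times the reduced class of the fiber
over a general point of $\Mbar_{1,1}$.

\vspace{6pt}
\noindent$\bullet$ Suppose some $m_j$ is positive. Then $\det J_j$ defines an
isogeny $C\to F$ of degree $m_j$. There are $\sigma(m_j)$ such covers of $F$,
and they have neither deformations nor automorphisms. So each connected
component is, scheme-theoretically, a component of the flag scheme of a fixed
abelian surface $F\times E$. The two obstruction theories differ by the trivial
line $T_E\Mbar_{1,1}$. Hence the virtual class of $V$ is the class
$[\,\cdot\,]_1$ of the flag scheme. By Lemma \ref{flaglem}(i) and (C2), it
vanishes for $\ell\geq2$ and is the reduced class for $\ell=1$.

\vspace{6pt}
Only the flags of Lemma \ref{flaglem}(iii) contribute. Let $(n,d,m,r)$ now be
the invariants of the single ideal $J$. The flag has invariants
$(kn,kd,k^2m,kr)$. In both cases, its contribution is $\sigma(m)[\pt]$ times
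$$\int_{[\Quot]^{\red}}\frac1{e(N)}
=\frac{(-1)^{(k-1)v}}{kz}\int_{[\Quot]^{\red}}c_{v+1}(\T^\vee)
=-\frac{(-1)^{kr}}{kz}\int_{[\Quot]^{\red}}c(\T)\,.$$
For $(n,d)\neq0$, the last integral is $\ee(nd-m,r)$, and the sum is
\eqref{Phi}. The terms with $n=d=0$ define $\Phi'$. \qed

\section{Families Donaldson-Thomas invariants}

\subsection{Overview}
We prove Theorem \ref{DT} by localization on a master space $\MM$. One fixed
locus is a product of $M$ with a curve. The other contributing loci are built
from $V$ and from a relative version of $M$. Only the degree of the relative
space over $\Mbar_{1,1}$ will matter.

\subsection{The master space}\label{master}
Let $U\subset\Sigma$ be the locus over which the fibers $F_t$ of $S$ are
nonsingular. Blow up $\Sigma\times U\times\PP^1$ along the product of the
diagonal with $0$, and view the result as a family of curves over
$U\times\PP^1$. Let $\CC^*$ act on the last factor with tangent weight $w$ at
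$0$. The fiber over $(t,0)$ is the union of $\Sigma$ and a rational curve, the
{\em cap}, attached at $t$. The strict transform of the diagonal is an
invariant section $t^*$ which meets the cap in its other fixed point.

An {\em expansion} $\Sigma'$ of a fiber is obtained by inserting a chain of
rational curves, possibly empty, at the node. Expansions form a smooth Artin
stack \cite{LW}. Let
$$\rho:S'=S\times_\Sigma\Sigma'\to S\,,$$
and let $B'\subset S'$ be the section. For fixed $(n,d,r)$, let $\MM$ be the
stack of data $(\Sigma',C,p,Z)$ with finite automorphism group, where
$(C,p)\in\fC$ and
\begin{enumerate}
\item[$\bullet$] $Z\subset S'\times C$ has the invariants of Section
\ref{introDT} and is flat over $C$ near the nodes,
\item[$\bullet$] $Z$ contains $L=B'\times\{p\}$, and $I_L/I_Z$ is supported
over finitely many nonsingular points of $\Sigma'$.
\end{enumerate}
In particular, $Z$ avoids the locus where $S'$ and $C$ are both singular, and
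$I_Z$ is perfect.

\begin{lem}\label{found}
\begin{enumerate}
\item[(i)] $\MM$ is a Deligne-Mumford stack, proper over $U\times\PP^1$.
\item[(ii)] Forgetting $p$ identifies $\MM$ with an open substack of the
Hilbert stack of the threefolds $S'\times C$. The fiber over $(t,\infty)$
is $M$.
\item[(iii)] The cosection $\sigma_S$ is surjective.
\end{enumerate}
\end{lem}

By (ii), $\MM$ carries the usual obstruction theory $\RHom(I_Z,I_Z)_0[1]$
relative to the stack of pairs $(\Sigma',C)$, see \cite{LW,MPT}. By (iii),
there is an equivariant reduced class of dimension 3.

\subsection{Proof of Lemma \ref{found}}
(i) Let $P=I_L/I_Z$. The automorphism group is finite if and only if every
inserted component of $\Sigma'$ meets the support of $P$ and the stabilizer of
$Z$ in $\mathrm{Aut}(C,p)$ is finite. The part of $P$ over a point of $\Sigma'$
has Euler characteristic bounded below in terms of its degrees, and positive if
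the degrees vanish. So the number of support points, and hence the length of
$\Sigma'$, is bounded.

For a given family $\Sigma'$, embed $S'$ in a projective space $\PP^a$ and
write $I_L$ as a quotient of a vector bundle on $\PP^a\times\mathcal E$, where
$\mathcal E\to\Mbar_{1,1}$ is the universal curve. Then $(C,p,P)$ is a point of
the stack of stable quotients on expansions of $\PP^a\times\mathcal E$. That
stack is proper \cite{LW}, and factoring through $I_L$ is a closed condition.
In particular, $\MM$ is of finite type.

Consider a family over the fraction field of a discrete valuation ring. After a
finite base change, the support of $P$ gives finitely many sections of the
family of expansions. There is a unique extension $\Sigma'$ in which these
sections specialize to nonsingular points and every inserted component contains
one of the limits. For this $\Sigma'$, the previous paragraph gives a unique
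stable extension of $(C,p,P)$. The support of a flat extension of $P$ is the
closure of the generic support. So the limit lies in $\MM$, and every limit in
$\MM$ is obtained in this way.

\vspace{6pt}
(ii) Let $Z_T$ be a flat family over an Artin local scheme $T$ whose closed
fiber lies in $M$ or in $\MM$. The push-forwards of $\cO_{Z_T}$ to $S'_T$ and
to $\Sigma'_T\times_TC_T$ are perfect and generically zero. They define
effective relative Cartier divisors \cite{KM}. We claim that these have the
form
\begin{equation}\label{form}
B'_T+(\text{divisor from }\Sigma'_T)\,,\qquad
\Sigma'_T\times\{p\}+(\text{divisor from }\Sigma'_T)
\end{equation}
for a unique section $p$ of the nonsingular locus of $C_T$.

For a closed point of $\MM$, the claim holds by definition. For a closed point
of $M$, the first part holds since $|B+dF|=B+|dF|$. The second divisor cuts out
a single nonsingular point of $C$ over a general point of $\Sigma$. These
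points are linearly equivalent because every map $\PP^1\to\Pic(C)$ is constant.
They coincide because $h^0(\cO_C(p))=1$.

Over $T$, we use $H^1(\cO_{S'})=H^1(\cO_{\Sigma'})=0$. The two line bundles
must then be $\cO(B'_T)$ and $\cO(p)$, for a unique $p$, twisted by line
bundles from $\Sigma'_T$. Both $\cO(B'_T)$ and $\cO(p)$ push forward to the
structure sheaf of $\Sigma'_T$, which proves \eqref{form}.

By \eqref{form}, $Z_T$ equals $L_T$ away from finitely many fibers. The
complement of these fibers is schematically dense in $L_T$, so
$L_T\subset Z_T$. Hence $\MM$ maps to the Hilbert stack by an \'etale
monomorphism, and every point of $M$ is in the image.

\vspace{6pt}
(iii) The symplectic form of $S$ identifies vertical vector fields with 1-forms
from $\Sigma$. So the class $\kappa\in H^1(T_S)$ corresponding to
$F\in H^1(\Omega_S)$ is represented by regluing $S$ along a vertical vector
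field over an open set of $\Sigma$ not containing $t$. The first order
deformation $\kappa$ then lifts to $S'$ and is trivial on the new components.
The obstruction to deforming $I_Z$ along $\kappa$ is mapped by $\sigma_S$ to
the obstruction to deforming $\cO(-B-dF)$. The latter is nonzero since
$F\cdot(B+dF)=1$. \qed

\subsection{Fixed loci}
The fixed locus over $\infty$ is $M\times U$, with normal weight $-w$.

Over $0$, the subscheme $Z$ is glued at the point $o\in Y=F_t\times C$ from a
part $Z_2$ over the cap and a part $Z_1$ over the rest of $\Sigma'$. Let
$M^{\rel}\to U$ be the moduli stack of stable data of the same kind as $Z_1$.
The proof of Lemma \ref{found} shows that $M^{\rel}$ is proper over $U$ and has
a reduced class, of dimension 1 for fixed $t$. Restriction of functions gives
an exact triangle
\begin{equation}\label{triangle}
\RHom(I_{Z_2},I_{Z_2}(-Y))\to\RHom(I_Z,I_Z)_0\to\RHom(I_{Z_1},I_{Z_1})_0\,.
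\end{equation}

At a fixed point, $Z$ is invariant under the action on the cap combined with an
action of a cover of $\CC^*$ on $(C,p)$. Whether the latter action is trivial
is a locally constant condition.

\begin{lem}\label{moving}
A fixed component along which the torus acts nontrivially on $C$ has vanishing
reduced class.
\end{lem}

\begin{proof}
All curves $C$ of such a component are singular. Let
$\cO(-\Gamma)=\det R\pr_{Y*}I_{Z_2}$. The degree $n_2$ of $\Gamma$ on
$F_t\times\{p\}$ is positive. Otherwise, $Z_2$ would lie over finitely many
nonsingular points of $C$. Then $Z_2$ would be empty and $Z_1$ would be
invariant over a component of $C$ moved by the torus, contrary to stability.

The rule $Z\mapsto\cO(-\Gamma)$ defines an invariant map
$\sigma_Y:\Ext^2(I_Z,I_Z)_0\to H^2(\cO_Y)$. The target has weight zero. Its
Chern class vanishes because $C$ is singular and $\Pic(U)=0$. Since $m=0$, the
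bundle $\cO(\Gamma)$ is locally an exterior product and extends over all
deformations of $(t,C)$. So $\sigma_Y$ descends to the absolute obstruction
sheaf.

Let $\kappa'\in H^1(\cO_C)\otimes H^0(T_{F_t})$ be nonzero. It deforms $Y$ by a
regluing which we can place away from $p$. The obstruction to deforming $Z_2$
along $\kappa'$ with $o$ fixed lies in $\Ext^2(I_{Z_2},I_{Z_2}(-Y))$. Via
\eqref{triangle}, its image under $\sigma_Y$ is the obstruction to deforming
$\cO(-\Gamma)$, which is nonzero since $n_2\neq0$. The obstruction attached to
$\kappa$ in the proof of Lemma \ref{found} is killed by $\sigma_Y$ and not by
$\sigma_S$. So $(\sigma_S,\sigma_Y)$ is surjective. It remains so on the weight
zero part, and (C2) applies.
\end{proof}

Let $\cF$ be the union of the remaining fixed components over $0$. There, $Z_2$
is a flag, with $t^*$ in the role of the point $0\in\PP^1$ of Section
\ref{flags}. By \eqref{triangle}, the virtual normal bundle has Euler class
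$e(N)(w-\psi)$, where $\psi$ is the cotangent class of $M^{\rel}$ at the point
where the cap is attached. For fixed $t$, stabilizing $C$ separately for $Z_1$
and $Z_2$ defines
$$\mathsf{st}:\cF_t\to M^{\rel}_t\times_{\Mbar_{1,1}}V\,.$$

\begin{lem}\label{product}
We have $\mathsf{st}_*[\cF_t]^{\red}
=\mathrm{diag}^!\big([M^{\rel}_t]^{\red}\times[V]^{\vir}\big)$, where
$\mathrm{diag}$ is the diagonal of $\Mbar_{1,1}$.
\end{lem}

\begin{proof}
We use the argument of Behrend's product formula \cite{B}. Let $\mathfrak D$ be
the stack of pairs of contractions $C\to C_1$, $C\to C_2$ of objects of $\fC$
such that no component is contracted by both. By \cite{B}, the map
$\mathfrak D\to\fC$ given by $C$ is \'etale, and
$\mathfrak D\to\fC\times_{\Mbar_{1,1}}\fC$ is proper and birational. The map
$\mathsf{st}$ is a base change of the latter.

Both $M^{\rel}_t$ and $V$ have perfect obstruction theories relative to $\fC$.
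For $M^{\rel}_t$, this holds because $p$ is a coordinate of the evaluation map
to the relative divisor $Y$. Pull-back along a contraction does not change
$\RHom$. So, by \eqref{triangle}, the obstruction theory of $\cF_t$ relative to
$\mathfrak D$ is the sum of the two in $K$-theory. The claim follows since
virtual pull-back commutes with proper push-forward.
\end{proof}

\subsection{Proof of Theorem \ref{DT}}
Let $\pi:\cC\to\MM$ be the universal genus 1 curve. We define $\mu(\alpha)$ on
$\cC$ using $R\rho_*\cO_Z$. Let $\xi$ be $\ch_2$ of the derived restriction of
$\cO_Z$ to the fiber over $t^*$, a class on $S_U\times_U\cC$. For a class
$\alpha$ on $S_U$, let
$$\nu(\alpha)=\pr_{\cC*}(\xi\cdot\alpha)\,.$$
Let $\omega\in H^2_c(U)$ and $\pt\in H^4_c(S_U)$ be the point classes.

The singular fibers of $S$ are irreducible and $D\cdot F=0$, so $D$ lifts to
$D_c\in H^2_c(S_U)$. Fiberwise inversion $\iota$ acts by $-1$ on
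$\{B,F\}^\perp$, since $S/\iota$ is a ruled surface. We may therefore assume
$\iota^*D_c=-D_c$. Then $D_c$ restricts to zero on the section. Consider the
equivariant classes
$$\Xi_0=\omega\lambda\,,\quad \Xi_1=\pi_*\big(\nu(D_c)\mu(D)\big)\,,\quad
\Xi_2=\omega\,\pi_*\big(\nu(1)^2\big)\,,\quad \Xi_3=\pi_*\nu(\pt)$$
in $H^4_c(\MM)$. Their integrals over $[\MM]^{\red}$ vanish for dimension
reasons. So localization gives
\begin{equation}\label{loc}
\int_{[M]^{\red}\times U}\Xi_i=\int_{[\cF]^{\red}}\frac{w\,\Xi_i}{e(N)(w-\psi)}\,.
\end{equation}
On the left, integration over $U$ turns the four classes into
$$\lambda\,,\qquad \pi_*\big(\mu(D)^2\big)\,,\qquad \pi_*\big(\mu(F)^2\big)\,,
\qquad \pi_*\mu(\pt)\,.$$

On $\cF$, let $(n,d,m)$ denote the invariants of the flag. By Lemma
\ref{flaglem}(ii), $\xi=[o]+z\Gamma$. Hence $\nu(1)=[p]+zn$. Since
$\pi_*([p]^2)=-\lambda$, we find
\begin{equation}\label{xi23}
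\Xi_2=\omega\,(-\lambda+2zn)\,,\qquad \Xi_3=\omega\,zd\,.
\end{equation}

For $\Xi_1$, let $s:\cC\to S_U$ be the map \eqref{smap} of the flag. Up to a
class pulled back from $\cC$, the class $\Gamma$ is the sum of the graph of $s$
and a multiple of the section. Both $D_c$ and $D$ vanish on the section and
have zero fiber integral. Therefore
$$\nu(D_c)=z\,s^*D_c\,,\qquad \mu(D)=\mu_1(D)+s^*D\,,$$
where $\mu_1$ is defined by $Z_1$. Applying $\iota$ to the flag alone is an
automorphism of $\cF$. It preserves the reduced class, $N$, $\psi$, and
$\mu_1(D)$, and it reverses the sign of $s^*D_c$. So the term
$s^*D_c\cdot\mu_1(D)$ contributes zero to \eqref{loc}. We may replace $\Xi_1$
by
\begin{equation}\label{xi1}
z\,\pi_*s^*(D_c\cdot D)=z\,(D\cdot D)\,\pi_*s^*\pt=\omega\,zm\,(D\cdot D)\,.
\end{equation}

All four integrands now contain $\omega$, so we may fix $t$ and apply Lemma
\ref{product}. Let $\Z^{\rel}$ be the generating series of the degrees of
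$[M^{\rel}_t]^{\red}$ over $\Mbar_{1,1}$. By Proposition \ref{vertex}, flags of
positive length contribute a multiple of $[\pt]$. This cuts
$[M^{\rel}_t]^{\red}$ down to dimension 0, so $\lambda$ and $\psi$ drop out of
their contributions. Flags of length 0 contribute only through the terms
$\lambda$. The series $\Phi'$ does not contribute since it has $n=d=m=0$.
By \eqref{xi23} and \eqref{xi1}, the generating series of the right sides of
\eqref{loc} are
$$\tfrac1{24}\Z^{\rel},\quad (D\cdot D)\,\Z^{\rel}\,u\partial_u\Phi\,,\quad
\Z^{\rel}\big(-\tfrac1{24}+2Q\partial_Q\Phi\big)\,,\quad
\Z^{\rel}\,q\partial_q\Phi$$
at $u=1$.

By the case $i=0$, $\Z^{\rel}$ is also the series of degrees of $[M]^{\red}$
over $\Mbar_{1,1}$. The fiber of $M$ over $(E,p)$ is a slice for the
translation action on the Hilbert scheme of $S\times E$. So
$\Z^{\rel}=-1/\chi_{10}$ by Theorem A. \qed

\section{The invariants of the Hilbert scheme}

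\subsection{Comparison of markings}
In $\Z(\gamma)$, the insertion is placed at an arbitrary point of $C$. In
Theorem B, it is placed at a relative point. The difference is expressed by the
series
$$W_n^j=\sum_{d,r}q^{d-1}y^r\int_{[\Quot_S(\eta;B+dF,r)]^{\red}}H^j\,c(\T)\,,
\qquad \eta\in S^{[n]}\,.$$
Let $\W^j=\sum_{n\geq0}e(S^{[n]})\,W^j_n\,Q^{n-1}$. By Theorem C and
G\"ottsche's formula, $\W^0=\W$. Let
$$\langle\gamma\rangle=\sum_{n\geq0}\langle\gamma\rangle^{S^{[n]}}_1Q^{n-1}\,,$$
where the terms $n=0,1$ are defined by integration over $[\mathcal Q]^{\red}$.

\begin{prop}\label{compare}
We have
\begin{align*}
\Z\big(\mu(D)^2\big)&=\big\langle\mu(D)^2\big\rangle\,,\\
\Z\big(\mu(F)^2\big)&=\big\langle\mu(F)^2\big\rangle+\tfrac1{24}\W^0\,,\\
\Z\big(\mu(\pt)\big)&=\big\langle\mu(\pt)\big\rangle-\tfrac1{24}\W^1\,.
\end{align*}
\end{prop}

\subsection{Proof of Theorem \ref{Main}}
Set $u=1$ and write $\Phi=\sum\Phi_nQ^n$. Theorem \ref{DT} and Proposition
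\ref{compare} give
\begin{equation}\label{FF}
\big\langle\mu(F)^2\big\rangle=-\frac{2Q\partial_Q\Phi}{\chi_{10}}-\frac{\E}{24}\,.
\end{equation}
The $Q^0$ coefficient of the left side vanishes because $F^2=0$ on
$S^{[1]}=S$. By \eqref{FJ}, we conclude $\Phi_1=-G_2\Theta^2$. On the other
hand, \eqref{Phi} gives $\Phi_1=-G_2\sum\ee(j,r)q^jy^r$. Hence
$$\sum_{j,r}\ee(j,r)\,q^jy^r=\Theta^2\,.$$
Substitution in \eqref{Phi} yields, at $u=1$,
\begin{equation}\label{Phieval}
\Phi=-\LL_0(\Theta^2G_2)-\frac1{24}\log\frac{\Theta}{y^{1/2}-y^{-1/2}}\,,\qquad
u\partial_u\Phi=-\LL_2(\Theta^2\,q\partial_qG_2)\,.
\end{equation}
The first two formulas of Theorem \ref{Main} follow.

By Proposition \ref{lagr} of Appendix \ref{app}, $\W^1=\mathsf h\,\W$ for a
series $\mathsf h$ independent of $Q$. So
$$\big\langle\mu(\pt)\big\rangle=-\frac{q\partial_q\Phi}{\chi_{10}}
+\frac{\mathsf h\,\W}{24}\,.$$
The $Q^{-1}$ coefficient of the left side vanishes because $S^{[0]}$ is a
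point. Hence $\mathsf h=24\,q\partial_q\Phi_0=-q\partial_q\log\Theta$, and
\eqref{Phieval} gives the third formula. \qed

\subsection{Proof of Proposition \ref{compare}}
Let $x$ be the section of $\mathcal E\to\Mbar_{1,1}$. Blow up
$\mathcal E\times\PP^1$ along $x\times0$, and denote the strict transform of
the section again by $x$. The two loci of nodes of this family of curves are
disjoint. Let $\MM'$ be the Hilbert stack \cite{LW} of the product of the
family with $S$, with expansions at the nodes. It is proper. The cosection
$\sigma_S$ is surjective as in Lemma \ref{found}, and $[\MM']^{\red}$ has
dimension 3.

Each insertion $\gamma$ defines an equivariant class in $H^4(\MM')$ by derived
restriction of $\cO_Z$ to $S\times x$. Its integral is zero. We evaluate the
integral by localization.

The fixed locus over $\infty$ is the universal curve of $M$. It contributes
$-\frac1w\int_{[M]^{\red}}\pi_*\gamma$.

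Over $0$, a fixed point consists of a pointed quasimap, with value
$\eta\in S^{[n]}$ at the marking, and a flag in $I_\eta$. The tangent line of
the cap at $x$ has class $z=-w-\lambda$. The smoothing of the node has class
$w+\lambda-\psi$, where $\psi$ is the cotangent class of the quasimap. There
are three cases.

\vspace{6pt}
\noindent$\bullet$ The flag has length 0. The contribution is
$\frac1w\int_{[\mathcal Q]^{\red}}\ev^*\gamma$, and Theorem B applies.

\vspace{6pt}
\noindent$\bullet$ The flag has positive length and the quasimap is
nonconstant. Use the triangle analogous to \eqref{triangle}. The cosection of
Theorem B is surjective and vanishes on the obstructions of the flag. The
cosection defined by $\det J_1$ is surjective on those obstructions by Lemma
\ref{flaglem}(i). So the reduced class vanishes by (C2).

\vspace{6pt}
\noindent$\bullet$ The quasimap is constant. Flags of length at least 2 do not
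contribute by Lemma \ref{flaglem}(i). Since $B+dF$ is primitive, only $k=1$
occurs in Lemma \ref{flaglem}(iii). The constant quasimaps form
$\Mbar_{1,1}\times S^{[n]}$, with virtual class $c_{2n}(S^{[n]})$ and
$\psi=\lambda$. We may therefore fix $\eta$, and the contribution is
$$\frac{e(S^{[n]})}{w}\int_{\Mbar_{1,1}}\int_{[\Quot_S(\eta;B+dF,r)]^{\red}}
\gamma\cdot\sum_ic_i(\T^\vee)z^{v-i}\,.$$
On $S\times\Quot$, we have $\Gamma=B+dF+H$. By Lemma \ref{flaglem}(ii),
$$\mu(D)=0\,,\qquad\mu(F)=z\,,\qquad\mu(\pt)=zH\,.$$
The reduced class has dimension $v+1$, and $v\equiv r\bmod 2$. So the inner
integrals for the three insertions are
$$0\,,\qquad -(-1)^rz\int c(\T)\,,\qquad (-1)^rz\int Hc(\T)\,.$$
Since $\int_{\Mbar_{1,1}}z=-\frac1{24}$, the Proposition follows. \qed

\section{Reconstruction}\label{sec:recon}

\subsection{Monodromy}
Let $X=S^{[n]}$ with $n\geq2$. Let $\delta\in H^2(X)$ be half of the
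exceptional divisor, so $(\delta,\delta)=2-2n$ and
$\delta\cdot\beta_{d,r}=-r$. Let $\mathcal I$ be the universal ideal sheaf and
$\mathbf v=(1,0,1-n)$ its Mukai vector. For $\alpha\in H^*(S)$, let
$\theta_k(\alpha)\in H^{2k}(X)$ be the components of
$$\pr_{X*}\Big(e^{\delta/(2n-2)}\,\ch(\mathcal I)\sqrt{\mathrm{td}_S}\cdot\alpha\Big)\,.$$
Then $\theta_1(\mathbf v)=0$, and $\theta_1$ identifies $\mathbf v^\perp$ with
$H^2(X)$. We use the following facts.
\begin{enumerate}
\item[$\bullet$] The classes $\theta_k(\alpha)$ generate $H^*(X)$ \cite{M1}.
\item[$\bullet$] $\mathrm{SO}(H^2(X))$ acts on the ring $H^*(X)$, and the maps
$\theta_k$ are equivariant. Integral elements which preserve the orientation of
the positive cone and act trivially on the discriminant group act as monodromy
operators \cite{M2}.
\item[$\bullet$] The invariants $\langle\,\cdot\,\rangle_{1,\beta}$ are
compatible with monodromy and are fixed by the stabilizer of $\beta$ in
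$\mathrm{SO}(H^2(X))$ \cite[Sections 1 and 2.2]{O2}.
\end{enumerate}

\subsection{Proof of Theorem \ref{Recon}}
We may assume $\beta=\beta_{d,r}$. The space $H^4(X)$ is spanned by products of
divisor classes and the classes $\theta_2(\alpha)$. By invariance under the
stabilizer of $\beta$, there are unique numbers
$a_\beta,b_\beta,a'_\beta,b'_\beta$ for which
\begin{align*}
\langle D_1D_2\rangle_{1,\beta}&=a_\beta\,(D_1,D_2)
+b_\beta\,(D_1\cdot\beta)(D_2\cdot\beta)\,,\\
\langle\theta_2(\alpha)\rangle_{1,\beta}&=a'_\beta\,\theta_0(\alpha)
+b'_\beta\,(\theta_1(\alpha)\cdot\beta)\,.
\end{align*}
The first two series of Theorem \ref{Main} give $a_\beta$ and $b_\beta$. Since
$\theta_0(\pt)=1$, $\theta_1(\pt)=\frac{\delta}{2n-2}$, and
$\mu(\pt)=\frac12\theta_1(\pt)^2-\theta_2(\pt)$, the third series gives
\begin{equation}\label{lin}
\langle\mu(\pt)\rangle_{1,\beta_{d,r}}=-\frac{a_\beta}{2(2n-2)}
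+\frac{r^2\,b_\beta}{2(2n-2)^2}-a'_\beta+\frac{r\,b'_\beta}{2n-2}\,.
\end{equation}
The Eichler transvection defined by $F$ and $\delta$ is a monodromy operator in
$\mathrm{SO}(H^2(X))$ which takes $\beta_{d,r}$ to
$\beta_{d+r+n-1,\,r+2n-2}$, see also \cite{O4}. The four numbers are the same
for both classes. The two instances of \eqref{lin} determine $a'_\beta$ and
$b'_\beta$. \qed

\section{Calculations}

\noindent$\bullet$ For $n=2$, Theorem \ref{Main} gives
$$\begin{array}{c|cccccc}
(\beta,\beta)&-5/2&-2&-1/2&0&3/2&2\\\hline
a_\beta&0&0&0&30&210&1260\\
b_\beta&1/8&0&0&0&315/8&160
\end{array}$$
For $(\beta,\beta)=7/2$ and $4$, we find $a_\beta=7920$ and $27720$. These eight
values of $a_\beta$ agree with those obtained from the conditional genus 1
classes of \cite[Table 1]{COT}.

\vspace{6pt}
\noindent$\bullet$ For $n=3$, $d\leq2$, and $r\geq0$, the nonzero values of
$a_\beta$ are
$$\begin{array}{c|cccc}
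(d,r)&(1,0)&(2,2)&(2,1)&(2,0)\\\hline
(\beta,\beta)&0&1&7/4&2\\
a_\beta&480&1260&7920&27720
\end{array}$$
For $d=0$ and $r=0,\pm1,\pm2$, we have $b_\beta=0,\ 3,\ -1/3$.

\vspace{6pt}
\noindent$\bullet$ The class $\beta_{0,1-n}$ is a line $\ell$ in a Lagrangian
$\PP^n\subset S^{[n]}$. Every genus 1 stable map is then a line with a
contracted elliptic tail, so
$$b_\beta=-\frac1{24}\int_{\PP(T\PP^n)}\sigma_1\cdot c_{2n-2}\big(T_{S^{[n]}}/T_\ell\big)\,,$$
where $\sigma_1$ is the Pl\"ucker class. The values $1/8$ for $n=2$ and $-1/3$
for $n=3$ match the above.

\appendix
\section{A point condition on Quot schemes}\label{app}

\begin{prop}\label{lagr}
There is a series $\mathsf h\in\QQ((y))[[q]]$ such that
$W_n^1=\mathsf h\,W_n^0$ for all $n\geq0$.
\end{prop}

\begin{proof}
We use the notation of Section \ref{quot} with $\Gamma=B+dF$, so
$l=r+n+d-1$. The class $\cK=\cO^{d+1}-\cV$ on $S^{[l]}$ has rank $l+n$. Write
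$c(\cK;x)=\sum_ic_i(\cK)x^{l+n-i}$. The push-forward formula for $\PP(\cV_0)$
gives
$$\int_{[\Quot]^{\red}}H^jc(\T)=\operatorname*{Res}_{h=0}\;
h^j\Big(\frac{1+h}{h}\Big)^{d+1}
\int_{S^{[l]}}c(T_{S^{[l]}})\frac{c(\cK;h)}{c(\cK;1+h)}\,.$$
Let $R_{n,d}(y,h)$ be the sum over $l$ of the last integral times $y^l$. By the
Carlsson-Okounkov vanishing \cite{CO}, \cite[Section 8]{GT1}, we have
$c_i(\cK)=0$ for $i>l+n$. So $R_{n,d}\in\QQ[[y,h]]$.

By Serre duality, $\cK=\cO^n+(\alpha^{[l]})^\vee$, where $\alpha^{[l]}$ is the
tautological class of $\alpha=\cO(-\Gamma)-\cO_\eta$. The class $\alpha$ has
rank 1, $c_1^2=2d-2$, and $c_2=n$. By \cite[Theorem 4.2]{EGL}, the generating
series of integrals of multiplicative classes of $T_{S^{[l]}}$ and
$\alpha^{[l]}$ is the exponential of a linear function of these Chern numbers.
Hence
$$R_{n,d}=R_0\,R_1^d\,R_2^n$$
for series $R_i$ independent of $n$ and $d$. Both $R_{0,0}$ and $R_{0,1}$ are
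units of $\QQ[[y,h]]$, so all three $R_i$ lie in $\QQ[[y,h]]$. We obtain
$$W_n^j=q^{-1}y^{1-n}\sum_{d\geq0}\Big(\frac qy\Big)^d\,
\mathrm{Coeff}_{h^d}\Big[h^j\,\varphi^d\,(1+h)R_0R_2^n\Big]\,,\qquad
\varphi=(1+h)R_1\,.$$
Let $\mathsf h$ be the solution of $\mathsf h=(q/y)\,\varphi(y,\mathsf h)$. By
Lagrange inversion, the sum over $d$ is the value at $h=\mathsf h$ of
$$\frac{h^j\,(1+h)R_0R_2^n}{1-(q/y)\,\partial_h\varphi}\,.$$
So $W^j_n=\mathsf h^j\,W_n^0$.
\end{proof}

\end{document}
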